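\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\setlist[enumerate]{label=$(\arabic*)$,leftmargin=*}

\def\A{\mathbb A}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\def\bd{\mathbf d}
\def\bY{\mathbf Y}
\def\lra{\longrightarrow}
\def\lcm{\operatorname{lcm}}
\def\dv{\operatorname{div}}
\def\NS{\operatorname{NS}}
\def\CH{\operatorname{CH}}
\def\Hdg{\operatorname{Hdg}}

\begin{document}
\title{Curves on very general complete intersections}
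\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By the Noether--Lefschetz theorem, the degree of a curve on a very general complete intersection surface of large multidegree is a multiple of the degree of the surface. We prove a version of this in every dimension and inside every smooth projective variety $W$. On a very general complete intersection of large multidegree $(d_1,\ldots,d_c)$, the numerical class of each curve is divisible by $d_1\cdots d_c$, up to an explicit factor whose prime divisors are at most $\dim W$. Away from a fixed finite set of primes, this determines the failure of the integral Hodge conjecture for one-cycles on these varieties, and the Chow groups of hypersurface complements in toric varieties. An example shows that exact divisibility fails in characteristic two.
\end{abstract}

\tableofcontents

%--------------------------------------------------------------------
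\section{Introduction}\label{intro_s}

Let $W$ be a smooth connected complex projective variety of dimension $r$, and let $H_1,\ldots,H_c$ be ample line bundles on it, with $1\leq c<r$. A \textbf{complete intersection of multidegree} $\bd=(d_1,\ldots,d_c)$ is a subvariety
\begin{equation}\label{X_e}
X=X_1\cap\cdots\cap X_c\subset W,\qquad X_i\in|d_iH_i|,
\end{equation}
of dimension $n=r-c$. It is \textbf{very general} if its equations lie outside a suitable countable union of proper closed subsets of the parameter space. We write
$$
d=d_1\cdots d_c,
$$
and we call $\bd$ \textbf{large} if every $d_i$ exceeds a bound that depends only on the other data under discussion.

The obvious curves on $X$ are its intersections with $(c+1)$-dimensional subvarieties of $W$, and their classes are divisible by $d$. For $n\geq 3$ the topology of $X$ imposes no such restriction, because $H_2(X,\Z)=H_2(W,\Z)$. This leads to three questions about a very general $X$ of large multidegree.
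\begin{enumerate}
\item \textit{Is the class of every curve on $X$ divisible by $d$?}
\item \textit{Which integral Hodge classes in $H_2(X,\Z)$ are algebraic?}
\item \textit{Are the Chow groups of $W-X$ obtained from those of $W$ by killing only the obvious cycles?}
\end{enumerate}

For surfaces in $\P^r$, the first question is answered by the Noether--Lefschetz theorem. For hypersurfaces of degree $d\geq 6$ in $\P^4$, a positive answer was conjectured by Griffiths and Harris \cite{GH}. In general, the questions concern an integral form of Nori's conjecture \cite{Nori} that $W$ and $X$ have the same rational Chow groups in codimension less than $n$.

The first divisibility results in dimension $n\geq3$ are due to Koll\'ar \cite{Trento}, who specialized a hypersurface to the generic projection of a polarized variety; see also \cite{DHS,SV}. Combining several such specializations, Paulsen \cite{Pa} answered the first question for hypersurfaces in $\P^{n+1}$ whose degree is prime to $n!$ and has no prime power factor larger than a constant times $d^{1/n}$. He notes that in prime degree even the failure of the integral Hodge conjecture is left open. For higher Picard number, Totaro \cite{To} found non-algebraic curve classes on hypersurfaces of bidegree $(3,4)$ in $\P^1\times\P^3$, and Asok, Fasel and Hopkins \cite{AFH} used the Chow groups of their complements to construct non-algebraizable vector bundles. When $c>1$, applying a theorem about hypersurfaces to one equation at a time gives at best divisibility by $\lcm(d_1,\ldots,d_c)$. The product appears in the work of Chen, Church and Zhao \cite{CCZ}, who study limits of stable maps to prove the inequality $\deg C\geq d_1\cdots d_c$ for curves on general complete intersections of large multidegree in $\P^r$.

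We answer the first question, up to a bounded factor, for every $W$ and all large multidegrees. Put
\begin{equation}\label{kappa_e}
\lambda=\lcm(1,\ldots,r-1),\qquad
\kappa=\kappa(r,c)=\lambda^c\prod_{p\ \mathrm{prime}}p^{\lfloor (r-1)/(p-1)\rfloor}.
\end{equation}
The prime divisors of $\kappa$ are at most $r$.

\begin{theorem}\label{Main_th}
Let $X\subset W$ be a very general complete intersection of large multidegree $\bd$. Then
$$
d_1\cdots d_c\ \big|\ \kappa\,(L\cdot C)
$$
for every curve $C\subset X$ and every line bundle $L$ on $W$. In particular, if the $d_i$ are prime to $r!$, then $d_1\cdots d_c$ divides $L\cdot C$.
\end{theorem}

The $d_i$ may be prime, and they may be equal to one another. For example, if $p$ is a large prime, every curve on a very general complete intersection of type $(p,\ldots,p)$ in $\P^r$ has degree divisible by $p^c$.

\begin{corollary}\label{Pr_cr}
Let $Z$ be a positive-dimensional subvariety of a very general complete intersection $X\subset\P^r$. If the multidegree is large and prime to $r!$, then $\deg X$ divides $\deg Z$. For an arbitrary multidegree, $\deg X$ divides $K_r\deg Z$, where the positive integer $K_r$ depends only on $r$.
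\end{corollary}

The next two statements address the second and third questions. Let $Z_2(X)$ be the group of integral Hodge classes in $H_2(X,\Z)$ modulo the classes of algebraic one-cycles.

\begin{corollary}\label{Hodge_cr}
Suppose $n\geq3$, and let $\rho$ be the Picard number of $W$. There is an integer $m\geq1$, depending only on $W$ and the $H_i$, such that a very general $X$ of large multidegree satisfies
$$
Z_2(X)[1/m]\cong\big(\Z/d_1\cdots d_c\Z\big)^{\rho}[1/m].
$$
\end{corollary}

\begin{corollary}\label{Chow_cr}
Let $W$ be a smooth projective toric variety of dimension $r\geq2$, with an ample line bundle $H$. There is an integer $m\geq1$ such that, for large $d$ and very general $X\in|dH|$,
$$
\CH^j(W-X)[1/m]\cong\big(\CH^j(W)/X\cdot\CH^{j-1}(W)\big)[1/m]\qquad\forall~j<r.
$$
\end{corollary}

\begin{remark}
We do not remove the factor $\kappa$, and we do not estimate how large $\bd$ has to be. Thus Theorem~\ref{Main_th} does not give exact divisibility at the primes $p\leq r$, and it does not reach the sharp range of degrees conjectured in \cite{GH,Pa}.
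\end{remark}

The proof follows a curve through a tree of specializations. When $L$ is the fiber class of a morphism to $\P^1$, divisibility is forced by equations that split into Galois conjugate factors. To reach this case, we first specialize $X$ so that it has high multiplicity along some centers. On the blowup, a multiple of $L$ becomes an integer combination of classes pulled back from varieties of lower dimension. Each of these classes is then tested on its own further specialization. The blowups need more positivity than $H_i$ has in general. We gain it in positive characteristic, by degenerating $W$ to a thickened cone over a Frobenius cover of a hyperplane section.

Section~\ref{Setup_s} introduces the objects on which the induction runs. Theorem~\ref{Main_th} is proved in Section~\ref{Proof_s} and the corollaries in Section~\ref{Comments_s}. In Section~\ref{Example_s} we show that the conjecture of Griffiths and Harris is false in characteristic two.

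%--------------------------------------------------------------------
\section{Degree groups and admissible tuples}\label{Setup_s}

Let $X$ be a projective scheme over a field $K$, with a line bundle $L$. Its \textbf{degree group}
$$
\D(X,L)\subset\Z
$$
is generated by the numbers $L\cdot C$, where $C$ runs over the integral curves in $X_\Omega$ and $\Omega$ is an algebraically closed extension of $K$. It does not depend on the scheme structure of $X$. The following standard lemma is the principle behind Koll\'ar's method. It does not require flatness.

\begin{lemma}\label{Spec_lm}
The degree group is independent of $\Omega$. If $\cX\to T$ is a projective morphism of Noetherian schemes, $L$ is a line bundle on $\cX$, and $t_0\in T$ lies in the closure of $t\in T$, then
$$
\D(\cX_t,L)\subset\D(\cX_{t_0},L).
$$
\end{lemma}

\begin{proof}
A curve $C$ in a geometric fiber over $t$ lies in a connected component of the relative Hilbert scheme. This component is projective over $T$, so its image contains $t_0$. Hence, over any algebraically closed extension of the residue field of $t_0$, it parametrizes a one-dimensional subscheme $C_0$ of the fiber. Since the universal subscheme is flat,
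$$
L\cdot C=\chi(L|_{C_0})-\chi(\cO_{C_0}),
$$
and the right side is the degree of $L$ on the one-cycle of $C_0$. The case $t_0=t$ gives the first claim.
\end{proof}

Fix an algebraically closed field $k$ of characteristic $\ell>0$ and an integer $\omega\geq1$. For a $\Q$-divisor $M$ on a normal variety, $\cO(M)$ is the sheaf of rational functions $g$ with $\dv(g)+M\geq0$. We write $M\sim M'$ if $M-M'$ is the divisor of a rational function. Line bundles are written additively.

For $m\geq1$, consider the $m$-dimensional \textbf{cone}
$$
S_m=\operatorname{Proj}k[y_0,\ldots,y_{m-1},z],\qquad\deg y_i=1,\quad\deg z=\omega,
$$
with vertex $o=\{y_0=\cdots=y_{m-1}=0\}$. The line bundle $\Theta=\cO(\omega)$ is generated by $y_0^\omega,\ldots,y_{m-1}^\omega,z$, and these sections define a finite morphism $S_m\to\P^m$. For $m=1$ it is an isomorphism. Put
$$
A_m=\tfrac1\omega\dv(y_0^\omega).
$$
This is an ample $\Q$-Cartier $\Q$-divisor. On $S_m-o$ it is the pullback of a hyperplane in $\P^{m-1}$, so it is Cartier and globally generated there.

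Suppose $m\geq2$. The open set $\{y_0\neq0\}$ is an affine space with coordinates $u_i=y_i/y_0$, for $1\leq i<m$, and $u_m=z/y_0^\omega$. A \textbf{grid} is a subset $\Gamma=\Gamma_0^m$ of this affine space, where $\Gamma_0\subset k$ has $m$ elements. A \textbf{box of side} $a\geq1$ is a subset $B=B_1\times\cdots\times B_m$ of $\Gamma$ with $|B_i|=a$ for all $i$. The points of $\Gamma$ are the boxes of side $1$. A box determines algebraically independent forms
$$
f_i=\prod_{\gamma\in B_i}(y_i-\gamma y_0)\quad(1\leq i<m),\qquad
f_m=\prod_{\gamma\in B_m}(z-\gamma y_0^\omega),
$$
whose common zero set is $B$. They define a dominant rational map
$$
\pi_B=(f_1:\cdots:f_m)\colon S_m\dashrightarrow S_{m-1},
$$
regular outside $B$.

\begin{lemma}\label{Box_lm}
Let $\phi\colon Y\to S_m$ be a surjective morphism from a normal projective variety, with $m\geq2$, and let $\Gamma$ be a grid. There are a birational morphism $\beta\colon Y'\to Y$ from a normal projective variety, which is an isomorphism over $S_m-\Gamma$, and effective $\Q$-Cartier $\Q$-divisors $E_x$ on $Y'$ lying over the points $x\in\Gamma$, with the following properties.
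\begin{enumerate}
\item For each box $B$, the map $\phi_B=\pi_B\circ\phi\circ\beta\colon Y'\to S_{m-1}$ is a surjective morphism.
\item The morphism $(\beta,(\phi_x)_{x\in\Gamma})\colon Y'\to Y\times\prod_{x\in\Gamma}S_{m-1}$ is finite.
\item Put $A=\beta^*\phi^*A_m$ and $F_B=\phi_B^*A_{m-1}$. If $B$ has side $a$, then
\begin{equation}\label{Box_e}
F_B\sim aA-\sum_{x\in B}E_x,\qquad\text{and hence}\qquad
\sum_{x\in B}F_x-F_B\sim(a^m-a)A.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\Gamma$, let $I_x$ be the ideal sheaf cosupported at $x$ and generated there by
$$
(u_1-x_1)^\omega,\ \ldots,\ (u_{m-1}-x_{m-1})^\omega,\ u_m-x_m.
$$
Let $Y'$ be the normalized blowup of $Y$ along $\prod_xI_x\cO_Y$, and define $E_x$ by $I_x\cO_{Y'}=\cO(-\omega E_x)$.

The sections $f_1^\omega,\ldots,f_{m-1}^\omega,f_m$ of $a\Theta$ have base ideal $\prod_{x\in B}I_x$. Therefore the composite of $\phi_B$ with the finite morphism $S_{m-1}\to\P^{m-1}$ is regular. Since $Y'$ is normal, $\phi_B$ is regular, and it is surjective because $\pi_B$ is dominant. This proves (1). The same sections, taken for the boxes of side $1$, embed the unnormalized blowup in $Y\times\prod_x\P^{m-1}$, which gives (2). Finally,
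$$
\omega F_B=\beta^*\phi^*\dv(f_1^\omega)-\omega\sum_{x\in B}E_x,
\qquad
\dv(f_1^\omega)=a\omega A_m+\omega\dv(f_1/y_0^a).
$$
Dividing by $\omega$ gives (3).
\end{proof}

Define integers $b_m$ by
$$
b_1=0,\qquad b_m=m^m(b_{m-1}+1)\quad\forall~m\geq2.
$$

\begin{definition}\label{Adm_dfn}
An \textbf{admissible tuple of level} $m$ is a tuple $\bY=(Y,\phi,M_1,\ldots,M_c)$, where $Y$ is a normal projective $k$-variety of dimension $r$, the morphism $\phi\colon Y\to S_m$ is surjective, and the $M_i$ are $\Q$-Cartier $\Q$-divisors, such that the divisors
$$
N_i=M_i-b_m\phi^*A_m
$$
satisfy the following conditions.
\begin{itemize}[leftmargin=*]
\item (A1) Each $N_i$ is ample.
\item (A2) There is a finite set $\Sigma\subset S_m$ containing $o$ such that, on $Y^\circ=\phi^{-1}(S_m-\Sigma)$, each $N_i$ is Cartier and is generated by its sections over $Y^\circ$.
\end{itemize}
\end{definition}

The sections in (A2) are not required to extend to $Y$. Note that the $M_i$ are also Cartier on $Y^\circ$. Regard
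$$
V_\bd(\bY)=\prod_{i=1}^cH^0\big(Y,\cO(d_iM_i)\big)
$$
as an affine space over $k$. For a point $g=(g_i)$ of this space, let $X_g$ be the union of $Y-Y^\circ$ and the common zero set of the sections $g_i$ of the line bundles $\cO(d_iM_i)|_{Y^\circ}$. These sets are the fibers of a closed subset of $Y\times V_\bd(\bY)$. We define
$$
\D_\bd(\bY)=\D(X_\eta,\phi^*\Theta),
$$
where $\eta$ is the generic point of $V_\bd(\bY)$. Curves contracted by $\phi$ have degree zero, so this group does not depend on $\Sigma$. By Lemma~\ref{Spec_lm},
\begin{equation}\label{Spec_e}
\D_\bd(\bY)\subset\D(X_g,\phi^*\Theta)
\end{equation}
for every $g$ with coordinates in an extension of $k$.

%--------------------------------------------------------------------
\section{Proof of the main theorem}\label{Proof_s}

We first bound the degree groups of admissible tuples, by induction on the level. We then degenerate $W$ to an admissible tuple of level $r$.

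The base case uses hypersurfaces over $\P^1$ whose generic fiber is a union of conjugate pieces. Such hypersurfaces were used by Starr \cite{St} to restrict the degrees of multisections, and related specializations appear in \cite{To}.

\begin{lemma}\label{One_lm}
If $\bY$ is admissible of level $1$ and $\bd$ is large, then
$$
\lambda^c\,\D_\bd(\bY)\subset d\,\Z[1/\ell].
$$
\end{lemma}

\begin{proof}
Choose a coordinate $t$ on $S_1-o\cong\A^1$ whose zero is not in $\Sigma$. Then $D=\{t=0\}$ is a Cartier divisor on $Y$, of dimension $r-1$, contained in $Y^\circ$. Write $d_i=\ell^{e_i}d_i'$ with $\ell\nmid d_i'$. By (A2), we can choose sections $\sigma_{i0},\ldots,\sigma_{i,r-1}$ of $\cO_D(\ell^{e_i}M_i)$ without common zeros. Put
$$
h_i(u)=\sum_{j=0}^{r-1}\sigma_{ij}u^j,
$$
and fix distinct $a_1,\ldots,a_c\in k$. The product of the $h_i(\zeta u)$ over the $d_i'$-th roots of unity $\zeta$ is a polynomial of degree at most $r-1$ in $u^{d_i'}$. Hence
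\begin{equation}\label{Norm_e}
\prod_\zeta h_i(\zeta u)=P_i\big(u^{d_i'}+a_i\big),\qquad
P_i(\tau)=\sum_{j=0}^{r-1}p_{ij}\tau^j,
\end{equation}
for some sections $p_{ij}$ of $\cO_D(d_iM_i)$.

Let $C\subset D\times\A^1$ be a curve on which every $P_i(\tau)$ vanishes and $\tau$ is non-constant. Let $K$ be its function field. We claim that
\begin{equation}\label{Index_e}
d_1'\cdots d_c'\ \big|\ \lambda^c\,[K:k(\tau)].
\end{equation}
After trivializing $M_i$ at the generic point of $C$, we may view $h_i$ as a polynomial over $K$. It is non-zero because the $\sigma_{ij}$ have no common zero. By (\ref{Norm_e}), some $d_i'$-th root $v_i$ of $\tau-a_i$ is a root of $h_i$. Thus $K(v_i)/K$ is a Galois extension of degree at most $r-1$, and so $[K(v_1,\ldots,v_c):K]$ divides $\lambda^c$. On the other hand, $k(v_i)/k(\tau)$ is totally ramified at $a_i$, where the other extensions $k(v_j)$ are unramified. Therefore $k(v_1,\ldots,v_c)$ has degree $d_1'\cdots d_c'$ over $k(\tau)$. It is a subfield of $K(v_1,\ldots,v_c)$, which proves (\ref{Index_e}).

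It remains to specialize to the equations $P_i$. For $0\leq j<r$ there is an exact sequence
$$
0\lra\cO\big(d_iM_i-(j+1)D\big)\lra\cO(d_iM_i-jD)\lra\cO_D(d_iM_i)\lra0,
$$
in which the last map is $g\mapsto(g/t^j)|_D$. The first sheaf has no $H^1$ when $d_i$ is large. This follows from (A1) and Serre vanishing, applied to each residue class of $d_i$ modulo an integer that makes $M_i$ Cartier. So $p_{ij}$ lifts to a section $g_{ij}$ of the middle sheaf. For $s\neq0$, put
$$
g_i(s)=\sum_{j=0}^{r-1}s^{-j}g_{ij}\in H^0\big(Y,\cO(d_iM_i)\big).
$$
Let $\cX\subset Y\times\P^1\times\A^1$ be the closure of the set of triples $(y,\tau,s)$ with $s\neq0$, $y\in X_{g(s)}$ and $\tau=t(y)/s$. On its generic fiber, $\tau^*\cO(1)$ is isomorphic to $\phi^*\Theta$.

Where $\tau\neq\infty$, the relation $t=s\tau$ holds on $\cX$. Hence a point of the fiber $\cX_0$ with $\tau\neq\infty$ lies in $D\times\A^1$. Near such a point, $\cX$ satisfies the regular equations
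$$
\sum_{j=0}^{r-1}\tau^j\,(g_{ij}/t^j)=0\qquad\forall~i=1,\ldots,c,
$$
whose restrictions to $D\times\A^1$ are $P_i(\tau)=0$. So (\ref{Index_e}) applies to every curve in $\cX_0$ on which $\tau$ is non-constant. The result follows from (\ref{Spec_e}) and Lemma~\ref{Spec_lm}.
\end{proof}

For $m\geq2$, let $\delta_m$ be the greatest common divisor of the numbers $a^m-a$ with $1\leq a\leq m$. By Newton interpolation at $0,1,\ldots,m$, it is the greatest common divisor of $a^m-a$ over all integers $a$. A prime $p$ divides all of these if and only if $p-1$ divides $m-1$, and $p^2$ does not divide $p^m-p$. Therefore
\begin{equation}\label{delta_e}
\delta_m=\prod_{(p-1)\mid(m-1)}p
\qquad\text{and}\qquad
\kappa=\lambda^c\,\delta_2\cdots\delta_r.
\end{equation}

\begin{proposition}\label{Adm_pr}
If $\bY$ is admissible of level $m$ and $\bd$ is large, then
$$
\lambda^c\,\delta_2\cdots\delta_m\,\D_\bd(\bY)\subset d\,\Z[1/\ell].
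$$
\end{proposition}

\begin{proof}
The case $m=1$ is Lemma~\ref{One_lm}, so assume $m\geq2$. Choose a grid $\Gamma$ disjoint from $\Sigma$ and apply Lemma~\ref{Box_lm}. Put
$$
\mu=b_{m-1}+1,\qquad M_i'=\beta^*M_i-\mu\sum_{x\in\Gamma}E_x,\qquad
\bY_B=(Y',\phi_B,M_1',\ldots,M_c').
$$
We first check that $\bY_B$ is admissible of level $m-1$ for every box $B$. Let $a$ be the side of $B$, and let $N_i'=M_i'-b_{m-1}F_B$. Since $b_m=\mu m^m$, the relations (\ref{Box_e}) give
\begin{align}
N_i'&\sim\beta^*N_i+(\mu-1)(a^m-a)A+\sum_{x\in B}F_x+\mu\sum_{x\in\Gamma-B}F_x,\label{A1_e}\\
N_i'&\sim\beta^*N_i+\mu(m^m-a)A+F_B-\mu\sum_{x\in\Gamma-B}E_x.\label{A2_e}
\end{align}
In (\ref{A1_e}), every $F_x$ has a positive coefficient and the nef divisor $A$ has a non-negative one. By Lemma~\ref{Box_lm}(2), $N_i'$ is ample. For (A2), take
$$
\Sigma_B=\{o\}\cup\pi_B\big(\Sigma\cup(\Gamma-B)\big)\subset S_{m-1}.
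$$
The open set $\phi_B^{-1}(S_{m-1}-\Sigma_B)$ maps into $Y^\circ$ and misses $E_x$ for all $x\notin B$. On it, the last term of (\ref{A2_e}) vanishes, and the other three are Cartier and globally generated. Thus $\bY_B$ is admissible.

There are finitely many boxes, and the tuples $\bY_B$ do not depend on $\bd$. So for large $\bd$ the proposition holds for all of them, by induction. The space $V_\bd(\bY_B)$ is the same for every $B$, and it is a linear subspace of $V_\bd(\bY)$ because $M_i'\leq\beta^*M_i$. Let $g$ be its generic point, and let $C$ be a curve in the geometric fiber $X_g\subset Y$ that is not contracted by $\phi$. Over $S_m-\Gamma$, the morphism $\beta$ is an isomorphism that identifies $M_i'$ with $M_i$. Hence the strict transform $C'\subset Y'$ lies in the set $X_g$ attached to $\bY_B$, for every $B$. Since $\omega F_B$ represents $\phi_B^*\Theta$, we get
$$
\lambda^c\,\delta_2\cdots\delta_{m-1}\,(\omega F_B\cdot C')\in d\,\Z[1/\ell]\qquad\forall~B.
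$$
Apply the second relation in (\ref{Box_e}) to a box of side $a$. As $\omega A\cdot C'=\phi^*\Theta\cdot C$, it gives
$$
\lambda^c\,\delta_2\cdots\delta_{m-1}\,(a^m-a)\,(\phi^*\Theta\cdot C)\in d\,\Z[1/\ell]\qquad\forall~a=1,\ldots,m.
$$
The result follows from the definition of $\delta_m$ and (\ref{Spec_e}).
\end{proof}

The degeneration in the next proof is an iterated form of Mori's degeneration of a hypersurface to a cyclic cover \cite{Mori}, which Koll\'ar \cite{Ko} used with inseparable covers. It is also related to Gattazzo's theorem that a Veronese variety is a set-theoretic complete intersection when the embedding is given by forms of degree a power of the characteristic; see \cite[Prp.~3.1]{BV}.

\begin{proposition}\label{Charl_pr}
Let $W$ be a smooth connected projective $k$-variety of dimension $r>c$, with ample line bundles $H_1,\ldots,H_c$ and a very ample line bundle $L$. If $\bd$ is large, the generic complete intersection $X$ of multidegree $\bd$ satisfies
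$$
\kappa\,\D(X,L)\subset d\,\Z[1/\ell].
$$
\end{proposition}

\begin{proof}
Put $b=b_r+1$, and choose a power $q>1$ of $\ell$ such that $qH_i-2bL$ is very ample for all $i$. Let $x_0,\ldots,x_h$ be a basis of $H^0(W,L)$. List the ordered pairs of distinct indices in $\{0,\ldots,h\}$ as $(\alpha_j,\alpha_j')$, for $1\leq j<J$. Put
$$
w_j=q^{j-1}\quad(1\leq j\leq J),\qquad w=w_J,\qquad\omega=qw.
$$
By Bertini's theorem, there is a linear form $f$ in the $x_\alpha$ whose zero scheme $Q\subset W$ is smooth and connected. Let $\Phi\colon Q'\to Q$ be the finite morphism with $\cO_{Q'}=\cO_Q^{1/q}$. Taking $q$-th roots of transition functions turns a line bundle $G$ on $Q$ into a line bundle $\frac1qG$ on $Q'$, whose $q$-th multiple is $\Phi^*G$. If $G$ is very ample, so is $\frac1qG$. We omit $\Phi^*$ from the notation.

\textit{Step 1: an admissible tuple.} Let $P^\circ$ be the total space of $wL$ over $Q'$, with tautological section $z$. Let $\varrho\colon P\to Q'$ be its completion to a $\P^1$-bundle, and let $E=P-P^\circ$. Choose sections $y_0,\ldots,y_{r-1}$ of $\frac1qL$ without common zeros. They define a finite surjection $Q'\to\P^{r-1}$. Together with $z$, they define a surjective morphism $\phi\colon P\to S_r$ with $\phi^{-1}(o)=E$. The morphism $(\varrho,\phi)$ is finite, and
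$$
\phi^*A_r\sim\varrho^*\big(\tfrac1qL\big)+\tfrac1\omega E.
$$
Represent $H_i$ by a divisor on $Q'$ and put $M_i=\varrho^*H_i+\frac b\omega E$. Then
$$
M_i-b_r\phi^*A_r\sim\varrho^*\big(\tfrac1q(qH_i-bL)\big)+\phi^*A_r.
$$
This divisor is ample on $P$, and it is Cartier and globally generated on $P^\circ$. So $\bY=(P,\phi,M_1,\ldots,M_c)$ is admissible of level $r$. Its sections are
\begin{equation}\label{Sections_e}
H^0\big(P,\cO(d_iM_i)\big)=\bigoplus_{0\leq e\leq d_ib/\omega}H^0(Q',d_iH_i-ewL)\,z^e.
\end{equation}

\textit{Step 2: the degeneration.} Let $U$ be the total space of $w_1L\oplus\cdots\oplus w_JL$ over $W$, with tautological sections $z_1,\ldots,z_J$. Define $\cV\subset U\times\A^1$ by
\begin{equation}\label{Family_e}
f=sz_1,\qquad
z_j^q-x_{\alpha_j'}\,x_{\alpha_j}^{\,w_{j+1}-1}=sz_{j+1}\quad\forall~1\leq j<J.
\end{equation}
For $s\neq0$ these equations determine $z_1,\ldots,z_J$ in turn, so $\cV_s\cong W$. For $s=0$ they say that the point of $W$ lies in $Q$ and that $z_1,\ldots,z_{J-1}$ are the $q$-th roots of given sections, while $z_J$ is free. These roots exist on $Q'$. Setting $z_J=z$, we obtain a bijective morphism $P^\circ\to\cV_0$.

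This morphism is a closed immersion. Indeed, the coordinate ring of $Q\cap\{x_\alpha\neq0\}$ is generated by the ratios $x_{\alpha'}/x_\alpha$, so the coordinate ring of its preimage in $Q'$ is generated by their $q$-th roots. If $(\alpha_j,\alpha_j')=(\alpha,\alpha')$, then $z_j/x_\alpha^{w_j}$ pulls back to $(x_{\alpha'}/x_\alpha)^{1/q}$. The same computation shows that the monomials $z_1^{\nu_1}\cdots z_{J-1}^{\nu_{J-1}}$ with $0\leq\nu_j<q$ give a surjection of coherent sheaves on $W$,
\begin{equation}\label{Surj_e}
\bigoplus_\nu\cO_W(-|\nu|L)\lra\Phi_*\cO_{Q'},\qquad|\nu|=\sum_j\nu_jw_j.
\end{equation}

Let $\P_w$ be the weighted projective space with coordinates $x_\alpha$ of weight $1$ and $z_j$ of weight $w_j$. Then $U$ is a closed subset of $W\times(\P_w-\{x=0\})$. Let $\overline\cV$ be the closure of $\cV$ in $W\times\P_w\times\A^1$. All weights divide $w$, so $\cO(w)$ is a line bundle on $\P_w$; let $\cL$ be its pullback to $\overline\cV$. By (\ref{Family_e}), the points of $\overline\cV-\cV$ satisfy
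$$
x=0,\qquad s=0,\qquad z_1=\cdots=z_{J-1}=0.
$$
Thus $\overline\cV-\cV$ maps to a single point of $\P_w$, and its curves have $\cL$-degree zero. On $\overline\cV_0$, the bundle $\cL$ is generated by the $x_\alpha^w$ and $z_J$. On $P$, the sections $x_\alpha^w$ and $z$ generate $w\varrho^*L+E\sim\phi^*\Theta$. Hence, for a curve in $P^\circ$, the $\cL$-degree of its closure in $\overline\cV_0$ equals the $\phi^*\Theta$-degree of its closure in $P$. On the other fibers, $\cL$ is $wL$.

\textit{Step 3: lifting the equations.} Let $\cK$ be the kernel of (\ref{Surj_e}). Fujita's vanishing theorem \cite{Fu}, which holds in every characteristic, says that for all sufficiently large $a$,
$$
H^1\big(W,\cK(aH_i+G)\big)=0\qquad\text{for every nef line bundle }G.
$$
For $e$ as in (\ref{Sections_e}) we have $ew\leq d_ib/q$. By the choice of $q$, the bundle $d_iH_i-ewL$ is then the sum of $\lfloor d_i/2\rfloor H_i$ and a nef bundle. So, for large $\bd$ and all such $e$, the twist of (\ref{Surj_e}) by $d_iH_i-ewL$ is surjective on global sections. It follows that every element of (\ref{Sections_e}) is the restriction to $P^\circ$ of a section of $d_iH_i$ over $U$.

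Let $g$ be the generic point of $V_\bd(\bY)$. After extending scalars, lift each $g_i$ to a section $\widetilde g_i$ over $U$. Let $\cX\subset\overline\cV$ be the union of $\overline\cV-\cV$ and the common zero set of the $\widetilde g_i$ in $\cV$. Its generic fiber $\cX_\eta$ is cut out in $W$ by sections of the bundles $d_iH_i$, so it is a specialization of $X$. By Lemma~\ref{Spec_lm} and Step~2,
$$
w\,\D(X,L)\subset\D(\cX_\eta,\cL)\subset\D(\cX_0,\cL)=\D_\bd(\bY).
$$
Since $w$ is a power of $\ell$, the result follows from Proposition~\ref{Adm_pr} and (\ref{delta_e}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main_th}]
The group $\NS(W)$ is generated by finitely many very ample classes, so it suffices to treat one very ample $L$. Spread $W$, the $H_i$ and $L$ out over a finitely generated subring $R\subset\C$. We may assume that the fibers are smooth, projective and geometrically connected, that the $H_i$ are relatively ample, and that $L$ is relatively very ample. For large $\bd$, the modules of sections of the $d_iH_i$ are projective and commute with base change. The equations of multidegree $\bd$ are then parametrized by a vector bundle $T\to\operatorname{Spec}R$, which is an integral scheme. Since $R$ is countable, the equations of a very general $X$ lie over the generic point of $T$.

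Choose two closed points of $\operatorname{Spec}R$ with different residue characteristics $\ell$ and $\ell'$. Apply Proposition~\ref{Charl_pr} to the two geometric fibers. By Lemma~\ref{Spec_lm}, for large $\bd$,
$$
\kappa\,\D(X,L)\subset d\,\Z[1/\ell]\cap d\,\Z[1/\ell']=d\,\Z.
$$
This is the assertion of the theorem.
\end{proof}

%--------------------------------------------------------------------
\section{Comments on Hodge classes and Chow groups}\label{Comments_s}

Theorem~\ref{Main_th} also restricts subvarieties of higher dimension. If $Z\subset X$ has dimension $e\geq1$ and $L_1,\ldots,L_e$ are line bundles on $W$, then $L_1\cdots L_{e-1}\cdot Z$ is represented by a one-cycle on $X$. Therefore
\begin{equation}\label{Higher_e}
d\ \big|\ \kappa\,(L_1\cdots L_e\cdot Z).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{Pr_cr}]
The first claim follows from (\ref{Higher_e}). For the second, choose $d_0$ such that Theorem~\ref{Main_th} holds in $\P^r$, for every $c<r$, whenever all $d_i\geq d_0$. The subvariety $Z$ lies on the very general complete intersection defined by those equations of $X$ that have degree at least $d_0$. The product of their degrees divides $\kappa(r,r-1)\deg Z$. So we can take $K_r=(d_0!)^r\kappa(r,r-1)$.
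\end{proof}

\begin{proof}[Proof of Corollary~\ref{Hodge_cr}]
For large $\bd$ the variety $X$ is smooth, and the Lefschetz hyperplane theorem identifies the Hodge structures $H_2(X,\Z)$ and $H_2(W,\Z)$. Let $\Hdg\subset H_2(W,\Z)$ be the group of Hodge classes, and let $G\subset\Hdg$ be generated by the curves on $X$. Put
$$
\gamma=H_1\cdots H_c\cdot H_1^{n-2},\qquad G_0=\gamma\cdot\NS(W)\subset\Hdg.
$$
Then $dG_0\subset G$. By the Lefschetz and Hodge index theorems for a complete intersection surface, the form $(L,L')\mapsto\gamma\cdot L\cdot L'$ on $\NS(W)/\text{torsion}$ has a non-zero discriminant $\Delta$. Let $m$ be the product of $\kappa$, $|\Delta|$ and the order of the torsion subgroup of $H_2(W,\Z)$.

Rational Hodge classes of complementary degrees pair perfectly. So, by the Lefschetz $(1,1)$ theorem, the map
$$
\Hdg[1/m]\lra\operatorname{Hom}\big(\NS(W),\Z[1/m]\big)\cong\Z[1/m]^\rho
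$$
is injective. It is already surjective on $G_0[1/m]$. Hence it is an isomorphism, and $G_0[1/m]=\Hdg[1/m]$. Theorem~\ref{Main_th} gives $G[1/m]\subset d\Hdg[1/m]$, and the inclusion $dG_0\subset G$ shows that equality holds. The claim follows, since $Z_2(X)=\Hdg/G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Chow_cr}]
The Chow ring of $W$ equals its integral cohomology ring, is torsion-free, and is generated by divisors; see \cite[Sec.~5.2]{Ful}. Put $e=r-j\geq1$. By the localization sequence, we must show that the class of every $e$-dimensional subvariety $Z\subset X$ lies in $dH\cdot H_{2e+2}(W,\Z[1/m])$.

If $2e\geq r$, the class of $Z$ in $H^{2(r-1-e)}(X,\Z)$ is restricted from $W$ by the Lefschetz hyperplane theorem, and the claim follows from the projection formula. If $2e<r$, then (\ref{Higher_e}) gives $\kappa[Z]\in d\,H_{2e}(W,\Z)$. In this range, the hard Lefschetz theorem shows that
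$$
H\colon H_{2e+2}(W,\Z)\lra H_{2e}(W,\Z)
$$
has finite cokernel. We take for $m$ the product of $\kappa$ and the orders of these cokernels.
\end{proof}

%--------------------------------------------------------------------
\section{Curves on threefolds in characteristic two}\label{Example_s}

Proposition~\ref{Charl_pr} says nothing about the prime $\ell$ in characteristic $\ell$. Exact divisibility can fail at this prime, however large the degree is, because the Frobenius morphism produces extra cycles.

\begin{proposition}
Let $k$ be algebraically closed of characteristic $2$. Every smooth hypersurface $X\subset\P^4_k$ of even degree $d$ carries a one-cycle of degree $d/2$. In particular, it contains a curve whose degree is not divisible by $d$.
\end{proposition}

\begin{proof}
Let $S\subset X$ be a hyperplane section. Up to constant terms,
$$
\chi(\cO_X(t))=\frac d6t^3+\frac{d(5-d)}4t^2+\frac{d(2d^2-15d+35)}{12}t,
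\qquad
\chi(\cO_S(t))=\frac d2t^2+\frac{d(4-d)}2t.
$$
The coherent sheaf $\cO_X^{1/2}$ has Hilbert polynomial $\chi(\cO_X(2t))$. Consider the class
$$
\xi=[\cO_X^{1/2}]-8[\cO_X]+2(5-d)[\cO_S]\in K_0(X).
$$
The cubic and quadratic terms of its Hilbert polynomial vanish, and the coefficient of $t$ is
\begin{equation}\label{Linear_e}
-\frac d2\,(2d^2-15d+35)+d(5-d)(4-d)\equiv\frac d2\pmod d.
\end{equation}
Thus $\xi$ has rank zero and its determinant has degree zero. The Picard group of $X$ is generated by $\cO_X(1)$ by \cite[Exp.~XII]{SGA2}, so the determinant is trivial. On a smooth projective threefold, a class of rank zero with trivial determinant is an integer combination of structure sheaves of curves and points. The curves in this combination form a one-cycle of degree (\ref{Linear_e}). Adding a multiple of a plane section gives a one-cycle of degree $d/2$.
\end{proof}

\begin{thebibliography}{99}

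\bibitem{AFH} A.~Asok, J.~Fasel, and M.~J.~Hopkins, \textit{Obstructions to algebraizing topological vector bundles}, Forum Math. Sigma 7 (2019), e6.

\bibitem{BV} L.~B\u{a}descu and G.~Valla, \textit{Grothendieck--Lefschetz theory, set-theoretic complete intersections and rational normal scrolls}, arXiv:0910.3847.

\bibitem{Trento} E.~Ballico, F.~Catanese, and C.~Ciliberto (eds.), \textit{Trento examples}, in Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992, 134--139.

\bibitem{CCZ} N.~Chen, B.~Church, and J.~Zhao, \textit{Curves on complete intersections and measures of irrationality}, with an appendix by M.~Swaminathan, arXiv:2406.12101.

\bibitem{DHS} O.~Debarre, K.~Hulek, and J.~Spandaw, \textit{Very ample linear systems on abelian varieties}, Math. Ann. 300 (1994), 181--202.

\bibitem{Fu} T.~Fujita, \textit{Vanishing theorems for semipositive line bundles}, in Algebraic geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983, 519--528.

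\bibitem{Ful} W.~Fulton, \textit{Introduction to toric varieties}, Ann. of Math. Studies 131, Princeton University Press, 1993.

\bibitem{GH} P.~Griffiths and J.~Harris, \textit{On the Noether--Lefschetz theorem and some remarks on codimension-two cycles}, Math. Ann. 271 (1985), 31--51.

\bibitem{SGA2} A.~Grothendieck, \textit{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

\bibitem{Ko} J.~Koll\'ar, \textit{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995), 241--249.

\bibitem{Mori} S.~Mori, \textit{On a generalization of complete intersections}, J. Math. Kyoto Univ. 15 (1975), 619--646.

\bibitem{Nori} M.~V.~Nori, \textit{Algebraic cycles and Hodge theoretic connectivity}, Invent. Math. 111 (1993), 349--373.

\bibitem{Pa} M.~Paulsen, \textit{On the degree of algebraic cycles on hypersurfaces}, J. Reine Angew. Math. 790 (2022), 137--148; arXiv:2109.06303.

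\bibitem{SV} C.~Soul\'e and C.~Voisin, \textit{Torsion cohomology classes and algebraic cycles on complex projective manifolds}, Adv. Math. 198 (2005), 107--127.

\bibitem{St} J.~Starr, \textit{A pencil of Enriques surfaces of index one with no section}, Algebra Number Theory 3 (2009), 637--652.

\bibitem{To} B.~Totaro, \textit{On the integral Hodge and Tate conjectures over a number field}, Forum Math. Sigma 1 (2013), e4.

\end{thebibliography}

\end{document}
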